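\documentclass[11pt,oneside]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\HW}{\mathcal{H}^{W}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\Lotimes}{\otimes^{\mathbf{L}}}
\DeclareMathOperator{\Hoch}{HH}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\wri}{wr}

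\begin{document}

\title{HOMFLY-PT homology for arbitrary diagrams and for virtual links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Khovanov and Rozansky define HOMFLY-PT homology from a braid closure. Abel showed that their construction is not invariant under the Reidemeister IIb move and gives no invariant of virtual links. We remove both obstructions by one change. The resolutions of a diagram are evaluated with a potential whose coefficients are all indeterminates, and only afterwards are these set to zero, in the derived sense. The resulting triply graded homology is defined by the cube of resolutions of any classical or virtual diagram, is invariant under all Reidemeister moves, and is HOMFLY-PT homology on classical links. Thus HOMFLY-PT homology extends to virtual links. We also answer Khovanov and Rozansky's question about the invariance of the theory with this potential, and we extend Rasmussen's spectral sequences and the Morton--Franks--Williams inequality to virtual links.
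\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Khovanov and Rozansky \cite{KR08b} assign a triply graded vector space $\HH(D)$ to an oriented link diagram $D$. One resolves the crossings of $D$ to obtain MOY graphs, takes the homology of a Koszul complex for each graph, and then takes the homology of the resulting cube. On closed braid diagrams this gives a link invariant, HOMFLY-PT homology. Abel \cite{Abe17} proved that it does not give one on general diagrams: $\HH(D)$ can change under the Reidemeister IIb move, in which the two strands have opposite orientations. He also showed that $\HH(D)$ is not an invariant of virtual links, even on closed virtual braids. Borodzik and Malashchuk \cite{BM26} later proved that any two knots have diagrams with the same $\HH(D)$, up to a grading shift.

We show here that the cube of resolutions of every diagram does compute HOMFLY-PT homology, once its vertices are evaluated differently. Consider the \emph{generic potential}
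\[
W(z)=w_1z+w_2z^2+\dots+w_mz^m\qquad\text{over}\qquad A_m=\QQ[w_1,\dots,w_m].
\]
For each resolution of $D$, take the homology of its matrix factorization with potential $W$. These groups form a cube, and hence a complex $\sC_m(D)$ of bigraded $A_m$-modules. For $m=0$ this is the complex studied by Abel. We take $m$ large instead, and define
\[
\HW(D)=H\bigl(\sC_m(D)\Lotimes_{A_m}\QQ\bigr),
\]
where each $w_k$ acts on $\QQ$ by zero. The result does not depend on the large integer $m$. If $D$ has $c$ crossings and no crossingless component, then $m=4c$ is large enough.

\begin{thm}[See Theorems \ref{thm:braid} and \ref{thm:main}]\label{thm:A}
The triply graded vector space $\HW(D)$ is invariant under all classical and virtual Reidemeister moves. It therefore defines an invariant $\HW(L)$ of oriented virtual links. If $L$ is classical, then $\HW(L)$ is the HOMFLY-PT homology of $L$, up to an explicit change of gradings.
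\end{thm}

The definition uses only the signs of the crossings and the way the strands connect them. It therefore applies also to links in thickened surfaces and in $\mathbb{RP}^3$ (Corollary \ref{cor:bundles}).

The generic potential is used to make one map injective, namely the saddle map that splits a small circle off a strand. When $W=0$ this map is zero. Once it is injective, the Reidemeister IIb move follows from a diagram chase.

This potential was proposed by Khovanov and Rozansky at the end of \cite[Section 1]{KR08b}, as a possible common generalization of HOMFLY-PT homology and equivariant $\mathfrak{sl}_N$ homology. They left open whether the resulting theory is invariant under the Markov moves. The case $m=1$ is their original construction.

\begin{thm}[See Theorem \ref{thm:fixed}]
Let $m\geq2$. The homology of $\sC_m(D)$ is not invariant under the Markov moves, even up to a grading shift. It is nevertheless the same for all closed braid diagrams of a given link that have at most $m$ strands, and this bound is sharp.
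\end{thm}

Let $\PP^W(L)$ be the Poincar\'e series of $\HW(L)$ in the variables $q,a,t$, and let $P^W(L)$ be its value at $t=-1$.

\begin{thm}[See Theorems \ref{thm:decat}, \ref{thm:slN} and \ref{thm:MFW}]
The virtual link invariant $P^W$ satisfies the HOMFLY-PT skein relation
\[
(aq)^{-1}P^W(L_+)-aq\,P^W(L_-)=(q-q^{-1})P^W(L_0)
\]
and specializes to Kauffman's Jones polynomial of virtual links. For each $N\geq 1$ there is a spectral sequence from $\HW(L)$ to a virtual link invariant which is $\mathfrak{sl}_N$ homology on classical links. The top $a$-degrees of $\HW$ for $L$ and for its mirror image give a lower bound for the virtual braid index.
\end{thm}

Removing the restriction to braid closures is Problem 1.34 of \cite{BKR26}; see the accounts in \cite{BC26,BM26}. The closest earlier result is due to Ballinger and Conners \cite{BC26}, who recently extended HOMFLY-PT homology to classical oriented tangles. They scan a planar diagram in Morse position and attach a functor to each elementary piece. The functor records an isotopy into a class of \emph{coherent} diagrams, on which the original construction is well behaved. Our construction involves no isotopy and no planar structure, which is why it applies to virtual links. On the virtual side, Khovanov and Rozansky \cite{KR07} extended the bigraded $\mathfrak{sl}_N$ theories. Evidence for a two-variable polynomial was given in \cite{BMMM14}, which also asks for its triply graded refinement. The skein relation alone does not determine such a polynomial \cite{MMP15}.

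Several of our tools come from earlier work. Placing modules at the crossings and Koszul factorizations on the edges follows Khovanov \cite{Kh07} and Webster \cite{Web07}. The two ways of building a MOY vertex from a smoothing and a virtual crossing are from \cite{KR07,AR17}, and Abel's analysis of the IIb move uses them too. Lemma \ref{lem:resolution} is modeled on the corresponding step in Rasmussen's construction of his spectral sequences \cite{Ras15}. Finally, Wu \cite{Wu13} found that the one-parameter potential $w\,z^{N+1}$ violates one of the two Markov stabilizations. The negative half of Theorem \ref{thm:fixed} is of the same kind.

\subsection*{Outline of the paper.}
Section \ref{sec:Koszul} fixes conventions and defines $\HW(D)$. In Section \ref{sec:braids} we identify it with HOMFLY-PT homology for closed braids. Section \ref{sec:general} treats general diagrams and proves invariance. Section \ref{sec:decat} concerns the decategorification and the specializations. The computation of the saddle maps for a curl is in Appendix \ref{sec:appendix}.

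\section{Koszul complexes with a generic potential}\label{sec:Koszul}

We work over $\QQ$ with the grading conventions of \cite{Abe17}. Shifts in the quantum, Hochschild and homological gradings are written as multiplication by $q$, $a$ and $t$. Variables called $x$, $y$ or $z$ have degree $q^2$, and $w_k$ has degree $a^{-2}q^{-2k}$. Thus $W$ has degree $a^{-2}$. For a polynomial $f$ we use the divided differences
\[
f[x,y]=\frac{f(x)-f(y)}{x-y},\qquad f[x,y,z]=\frac{f[x,z]-f[y,z]}{x-y}.
\]
They are symmetric polynomials, and $f[x,x]=f'(x)$.

\subsection{Balanced modules}

\begin{defn}
Let $\xx=x_1,\dots,x_n$ and $\yy=y_1,\dots,y_n$. A $q$-graded $\QQ[\xx,\yy]$-module $M$ is a \emph{balanced module on $n$ edges} if $\sum_i(x_i^k-y_i^k)$ acts on it by zero for all $k\geq1$. Its \emph{Koszul complex} is
\[
\sK_m(M)=\Lambda(\theta_1,\dots,\theta_n)\otimes A_m\otimes M,\qquad \deg\theta_i=aq^2,
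\]
with differential $d=d_0+d_W$, where
\[
d_0=\sum_i(x_i-y_i)\,\theta_i^*,\qquad d_W=\sum_iW[x_i,y_i]\,\theta_i ,
\]
and $\theta_i^*$ is the odd derivation dual to $\theta_i$. We write $\sH_m(M)$ for the homology of $\sK_m(M)$. The subscript $m$ always refers to the degree of the potential.
\end{defn}

We have $d_0^2=d_W^2=0$ and $d_0d_W+d_Wd_0=\sum_i(W(x_i)-W(y_i))=0$. The differential has degree $a^{-1}$, so $\sH_m(M)$ is a bigraded $A_m[\xx,\yy]$-module. Since $d\theta_i+\theta_id=x_i-y_i$, the variables $x_i$ and $y_i$ have the same action on it. The functor $\sK_m$ is exact, so a short exact sequence of balanced modules gives a natural long exact sequence for $\sH_m$. For $m=0$ we obtain Hochschild homology: $\sH_0(M)=\bigoplus_j\Hoch_j(M)$, with $\Hoch_j(M)$ in degree $a^j$.

The next lemma is a form of the usual mark removal lemma.

\begin{lem}\label{lem:contract}
Let $Y$ be a $\ZZ/2$-graded vector space with an odd operator $d'$ and even operators $b,c$. Suppose that these commute and that $(d')^2+bc=0$. Give $\Lambda(\theta)\otimes Y$ the differential $d=d'+b\theta^*+c\theta$, where $d'$ anticommutes with $\theta$. If $b$ is injective, then the projection onto $Y/bY$ is a quasi-isomorphism. If $c$ is injective, so is the projection onto $\theta(Y/cY)$.
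\end{lem}

\begin{proof}
The first projection has kernel $bY\oplus\theta Y$. On the kernel define $h(by)=\theta y$ and $h(\theta y)=0$. Then $dh+hd=1$. For the second statement, exchange the roles of $\theta$ and $\theta^*$.
\end{proof}

We call $(b,c)$ a \emph{row}, and applying the lemma is called \emph{contracting} it. In particular, suppose that $x_i-y_i$ is injective on $M$. Then $M/(x_i-y_i)M$ is balanced on the other $n-1$ edges, and contracting the $i$th edge gives a natural isomorphism $\sH_m(M)\cong\sH_m(M/(x_i-y_i)M)$.

\begin{lem}\label{lem:free}
Let $M$ be balanced on $n\geq1$ edges, and let $m\geq2n$. Then $w_m$ acts injectively on $\sH_m(M)$.
\end{lem}

\begin{proof}
Put $g(z)=z^{m-2n}\prod_i(z-x_i)(z-y_i)$, and write $z^m=g(z)+\sum_{k<m}c_kz^k$ with $c_k\in\QQ[\xx,\yy]$. Setting $\tilde w_k=w_k+c_kw_m$, we have
\[
W(z)=\sum_{k=1}^{m-1}\tilde w_kz^k+c_0w_m+w_mg(z).
\]
Since $g(x_i)=g(y_i)=0$, the last two terms contribute nothing to $W[x_i,y_i]$. The elements $\tilde w_1,\dots,\tilde w_{m-1},w_m$ are polynomial generators of $A_m[\xx,\yy]$ over $\QQ[\xx,\yy]$, and in these generators $d$ does not involve $w_m$. Hence $\sK_m(M)\cong\sK_{m-1}(M)\otimes\QQ[w_m]$ as complexes of $\QQ[w_m]$-modules.
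\end{proof}

\subsection{Marked diagrams and MOY graphs}

A \emph{diagram} will mean an oriented virtual link diagram \cite{Ka99}, and a \emph{crossing} will mean a classical crossing. Place finitely many marks on a diagram $D$, so that every component passes through a mark or a crossing. Cutting $D$ at the marks and crossings, but not at the virtual crossings, divides it into \emph{edges}. An edge $e$ carries a variable $y_e$ at its tail and a variable $x_e$ at its head.

To a mark with incoming variable $x$ and outgoing variable $y$ we assign $I=\QQ[x,y]/(y-x)$. At a crossing we give the incoming variables the local names $x_1,x_2$ and the outgoing variables the local names $y_1,y_2$, so that the oriented smoothing joins $x_i$ to $y_i$. The module of the \emph{MOY vertex} is
\[
B=\QQ[x_1,x_2,y_1,y_2]\big/\bigl(y_1+y_2-x_1-x_2,\ (y_1-x_1)(y_1-x_2)\bigr).
\]
In $B$ put
\[
u=x_1-y_1=y_2-x_2,\qquad v=x_2-y_1=y_2-x_1 ,
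\]
so that $B=\QQ[y_1,u,v]/(uv)$. The quotient $S=B/uB$ is the module of two marks on the oriented smoothing. The quotient $V=B/vB$ is the module of two marks on the strands of a virtual crossing. There are exact sequences
\begin{equation}\label{eq:ses}
0\to q^2S\xrightarrow{\ \chi_i\ }B\to V\to0,\qquad\qquad 0\to q^2V\xrightarrow{\ u\ }B\xrightarrow{\ \chi_o\ }S\to0,
\end{equation}
where $\chi_i$ is multiplication by $v$ and $\chi_o$ is the quotient map. To positive and negative crossings we assign the complexes
\[
F_+=\bigl(S\xrightarrow{\chi_i}tq^{-2}B\bigr),\qquad F_-=\bigl(t^{-1}B\xrightarrow{\chi_o}S\bigr).
\]
Exchanging the local indices $1$ and $2$ changes only the sign of $\chi_i$, so it gives isomorphic complexes.

Let $M(D)$ be the tensor product over $\QQ$ of these complexes and of the modules at the marks. It is a complex of balanced modules on the edges of $D$. It has one summand for each \emph{resolution} $\Gamma$, that is, for each choice of $S$ or $B$ at every crossing. We write $\sK_m(\Gamma)$ and $\sH_m(\Gamma)$ for the Koszul complex and the homology of this summand, without its grading shift.

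\begin{defn}
Let $\wri(D)$ be the writhe of $D$. We set
\[
\sC_m(D)=(aq^2)^{\wri(D)}\,\sH_m\bigl(M(D)\bigr),
\]
where $\sH_m$ is applied to each term. This is a bounded complex of bigraded $A_m$-modules. Its differential $d_c$ has degree $t$.
\end{defn}

\begin{rem}\label{rem:KR}
In \cite{KR08a,KR08b,Abe17} each of $I$, $S$ and $B$ is replaced by a Koszul factorization, whose rows $(b,c)$ have as first entries a regular sequence generating the defining ideal. The maps used there lift $\pm\chi_i$ and $\chi_o$. Contracting these rows shows that $\sC_m(D)$ is the Khovanov--Rozansky complex for the potential $W$. In particular, the homology of $\sC_0(D)$ is $(aq^2)^{\wri(D)}\HH(D)$.
\end{rem}

For a virtual braid word $\gamma$ on $n$ strands, let $F(\gamma)$ be the complex of $\QQ[\xx]$-bimodules obtained by tensoring, over the intermediate polynomial rings, one copy of $F_+$, $F_-$ or $V$ for each letter. For a classical braid this is the Rouquier complex. Its terms are direct sums of shifted \emph{Bott--Samelson bimodules}, which are the tensor products of MOY vertices on adjacent strands.

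\begin{lem}\label{lem:marks}
Up to isomorphism, $\sC_m(D)$ does not depend on the marks. If $D$ contains a virtual braid $\gamma$, then the pieces of $\gamma$ and the edges between them may be replaced by $F(\gamma)$. In particular, if $D$ is the closure of a virtual braid $\beta$ on $n$ strands, then $\sC_m(D)\cong(aq^2)^{\wri(D)}\sH_m(F(\beta))$, where $F(\beta)$ is balanced on the $n$ closing edges.
\end{lem}

\begin{proof}
Each of $I,S,B,V$ is free over the polynomial ring of its incoming variables. So if the incoming edges of a piece start at other pieces, their differences $x_e-y_e$ form a regular sequence on the tensor product, and these edges can be contracted. This removes an inserted mark. For a braid, put a mark at the bottom of each strand and two marks at each virtual crossing, and contract the interior edges from the bottom up.
\end{proof}

\subsection{Setting the potential to zero}

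\begin{defn}
An integer $m\geq 0$ is \emph{admissible} for $D$ if $w_k$ acts injectively on $\sC_k(D)$ for every $k>m$.
\end{defn}

By Lemma \ref{lem:free}, if $D$ has $n$ edges then every $m\geq2n-1$ is admissible. Suppose that $m$ is admissible and $k>m$. The exact sequence $0\to\sK_k\xrightarrow{w_k}\sK_k\to\sK_{k-1}\to0$ gives $\sC_k(D)/w_k\sC_k(D)\cong\sC_{k-1}(D)$. Since $w_k$ acts injectively, this quotient is also the derived quotient. Therefore
\begin{equation}\label{eq:basechange}
\sC_k(D)\Lotimes_{A_k}A_m\simeq\sC_m(D)\qquad\text{for $m$ admissible and $k\geq m$.}
\end{equation}
For complexes of bigraded $A_m$-modules, $\simeq$ denotes isomorphism in the derived category.

\begin{defn}\label{def:HW}
For $m$ admissible, let $\HW(D)$ be the homology of $\sC_m(D)\Lotimes_{A_m}\QQ$. Explicitly, it is the homology of
\begin{equation}\label{eq:explicit}
\Lambda(\xi_1,\dots,\xi_m)\otimes\sC_m(D),\qquad \partial=d_c+\sum_kw_k\xi_k^*,\qquad\deg\xi_k=t^{-1}a^{-2}q^{-2k}.
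\end{equation}
By \eqref{eq:basechange}, it does not depend on $m$. We denote its Poincar\'e series by $\PP^W(D)$.
\end{defn}

\begin{example}\label{exa:unknot}
For a circle $O$ with one mark, the only row is $(0,W'(x))$. For $m\geq1$ we get $\sC_m(O)=aq^2A_m[x]/(W'(x))$. Resolve this module by multiplication by $W'(x)$, and then set all $w_k$ to zero. This gives
\[
\PP^W(O)=\frac{aq^2+a^{-1}t^{-1}}{1-q^2}.
\]
\end{example}

\section{\texorpdfstring{$\HW(D)$}{The homology} for closed braid diagrams}\label{sec:braids}

In this section all braids are classical. We use two known results. The first is due to Rasmussen \cite[Section 4]{Ras15}; see also \cite{WW08}. The second is the acyclicity lemma of Peskine and Szpiro \cite{PS73}; see also \cite[Section 1.4]{BH93}.

\begin{prop}\label{prop:known}\leavevmode
\begin{enumerate}
\item If $M$ is a Bott--Samelson bimodule on $n$ strands, then each $\Hoch_j(M)$ is a finitely generated free $\QQ[x_1,\dots,x_n]$-module.
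\item Let $0\to E_0\to E_1\to\dots\to E_n$ be a complex of finitely generated free modules over a regular Noetherian ring. If its localization at every prime of height less than $n$ is exact at $E_0,\dots,E_{n-1}$, then so is the complex itself.
\end{enumerate}
\end{prop}

Let $M$ be balanced on $n$ edges, and put $E_j(M)=\Hoch_j(M)\otimes A_m$. This is the $d_0$-homology of $\sK_m(M)$ in exterior degree $j$, and $d_W$ induces maps $E_j(M)\to E_{j+1}(M)$. The top term $E_n(M)$ is the space of $d_0$-cycles of exterior degree $n$. These are also $d$-cycles, so there is a map $\epsilon\colon E_n(M)\to\sH_m(M)$. All these maps are natural in $M$.

\begin{lem}\label{lem:resolution}
Let $M$ be a Bott--Samelson bimodule on $n$ strands, and let $m\geq n$. Then
\[
0\to a^{-n}E_0(M)\xrightarrow{d_W}a^{1-n}E_1(M)\xrightarrow{d_W}\cdots\xrightarrow{d_W}E_n(M)\xrightarrow{\ \epsilon\ }\sH_m(M)\to0
\]
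is a resolution by free bigraded $A_m$-modules.
\end{lem}

\begin{proof}
Let $T=A_m[x_1,\dots,x_n]$ and $J=(W'(x_1),\dots,W'(x_n))\subset T$. Project the zero set of $J$ to the space of coefficients $(w_1,\dots,w_m)$. The fibers over nonzero points are finite, and the fiber over the origin has dimension $n\leq m$. So the zero set has dimension at most $m$, and $J$ has height at least $n$.

The operator $\theta_i^*$ anticommutes with $d_0$, so it acts on $E_\bullet(M)$. There we have
\[
\theta_i^*d_W+d_W\theta_i^*=W[x_i,y_i]=W'(x_i).
\]
Hence $J$ annihilates the homology of $E_\bullet(M)$, and this complex is exact at every prime of $T$ of height less than $n$. By Proposition \ref{prop:known}, it is exact except at $E_n(M)$.

Now filter $\sK_m(M)$ by the polynomial degree $p$ in the variables $w_k$. An element of exterior degree $j$ has $a$-degree $j-2p$. Since $0\leq j\leq n$, the filtration is finite in each $a$-degree. The first page of the spectral sequence is $(E_\bullet(M),d_W)$, so the second page lies in exterior degree $j=n$. All its $a$-degrees have the same parity, so the later differentials vanish. Moreover, only one value of $p$ occurs in each $a$-degree. It follows that $\epsilon$ induces an isomorphism from $E_n(M)/d_WE_{n-1}(M)$ onto $\sH_m(M)$. The shifts in the statement compensate for the degree $a^{-1}$ of $d_W$.
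\end{proof}

\begin{thm}\label{thm:braid}
Let $D$ be the closure of a classical braid $\beta$ on $n$ strands. Every $m\geq n$ is admissible for $D$. If $\HH_{(j)}(D)$ denotes the part of $\HH(D)$ in Hochschild degree $j$, then
\[
\HW(D)\cong(aq^2)^{\wri(D)}\bigoplus_{j=0}^n(at)^{j-n}\,\HH_{(j)}(D).
\]
Equivalently, if $\PP(D)$ is the Poincar\'e series of the HOMFLY-PT homology $\HH(D)$, then
\[
\PP^W(D)(q,a,t)=(aq^2)^{\wri(D)}(at)^{-n}\,\PP(D)(q,a^2t,t).
\]
\end{thm}

\begin{proof}
Let $k>n$. Reducing the resolution of $\sH_k(M)$ modulo $w_k$ gives the resolution of $\sH_{k-1}(M)$. Thus $\Tor_1^{A_k}(\sH_k(M),A_k/(w_k))=0$, which says that $w_k$ acts injectively. With Lemma \ref{lem:marks} this proves admissibility.

Let $m\geq n$, and apply the natural resolution to each term of $F(\beta)$. We obtain a quasi-isomorphism to $\sC_m(D)$ from the total complex of
\[
(aq^2)^{\wri(D)}\bigoplus_j(at)^{j-n}\Hoch_j(F(\beta))\otimes A_m ,
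\]
with differentials $d_c$ and $d_W$. This is a bounded complex of free $A_m$-modules, so it computes the derived tensor product. Setting all $w_k$ to zero kills $d_W$. What remains is the complex $\Hoch_*(F(\beta))$, regraded as stated, and its homology is $\HH(D)$.
\end{proof}

\section{\texorpdfstring{$\HW(D)$}{The homology} for general link diagrams}\label{sec:general}

We now compare diagrams that differ by one move. In each case we fix a resolution of the crossings not involved in the move, and construct quasi-isomorphisms that are natural in the modules at those crossings. By naturality they commute with the other differentials of the cube. They therefore give quasi-isomorphisms of the total complexes.

\subsection{Virtual moves and braidlike isotopy}

\begin{prop}\label{prop:braidlike}
For every $m$, the complex $\sC_m(D)$ is unchanged up to isomorphism by the virtual and semivirtual Reidemeister moves and by the Z-moves. It is unchanged up to homotopy equivalence by the Reidemeister IIa move and by the move $\sigma_1\sigma_2\sigma_1\leftrightarrow\sigma_2\sigma_1\sigma_2$.
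\end{prop}

\begin{proof}
The virtual and semivirtual moves change neither the crossings nor the edges. A Z-move exchanges a crossing with an adjacent virtual crossing and preserves its sign. This only exchanges the local indices $1$ and $2$. Rouquier \cite{Rou06} proved that $F(\sigma\sigma^{-1})$ and $F(\sigma^{-1}\sigma)$ are homotopy equivalent to $F(1)$, and that $F(\sigma_1\sigma_2\sigma_1)$ is homotopy equivalent to $F(\sigma_2\sigma_1\sigma_2)$, as complexes of graded bimodules. Now use Lemma \ref{lem:marks} and the additivity of $\sH_m$.
\end{proof}

\subsection{Reidemeister I}\label{sub:RI}

Consider a curl, that is, a crossing whose ends $y_2$ and $x_2$ are joined by an edge. Call this edge the \emph{loop}, and let $\theta$ be its exterior generator. Fix a resolution of the other crossings. For $X=S,B,V$, write $\sK(X)$ and $\sH(X)$ for the Koszul complex and its homology when $X$ is placed at the curl.

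Let $(\bar Y,d')$ be the Koszul complex obtained by replacing the curl with a mark whose variable is $x$, and let $G$ be its homology. Contracting the loop identifies $\sH(V)$ with $G$. The connecting maps of the two sequences \eqref{eq:ses} are therefore maps
\[
\delta\colon G\to\sH(S),\qquad\mu\colon\sH(S)\to G .
\]
They are the virtual saddle maps of \cite{KR07}, which here split off and absorb a small circle. If $z$ is the variable on that circle, then $\sK(S)=\Lambda(\theta)\otimes\bar Y[z]$ with differential $d'+W'(z)\theta$. By the long exact sequence of the subcomplex $\theta\bar Y[z]$, multiplication by $\theta$ gives an injection
\begin{equation}\label{eq:inject}
G[z]\big/W'(z)G[z]\hookrightarrow\sH(S).
\end{equation}

\begin{lem}\label{lem:saddle}
For every $m$ and every $g\in G$,
\[
\mu(\theta g)=-g,\qquad\delta(g)=\theta\,W'[z,x]\,g .
\]
\end{lem}

The proof is a direct computation, given in Appendix \ref{sec:appendix}.

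\begin{prop}\label{prop:RI}
Suppose that the diagram has $n$ edges and that $m\geq2n$. Then there are natural exact sequences
\begin{align}
&0\to a^{-1}q^{-2}G\xrightarrow{\ \delta\ }\sH(S)\xrightarrow{\ \chi_i\ }q^{-2}\sH(B)\to0,\label{eq:pos}\\
&0\to\sH(B)\xrightarrow{\ \chi_o\ }\sH(S)\xrightarrow{\ \mu\ }aq^2G\to0.\label{eq:neg}
\end{align}
Consequently, removing a curl of either sign preserves $\sC_m(D)$ up to quasi-isomorphism.
\end{prop}

\begin{proof}
By Lemma \ref{lem:saddle}, $\mu$ is surjective. By Lemma \ref{lem:free}, $w_m$ acts injectively on $G$. As polynomials in $z$, both $W'(z)$ and $W'[z,x]$ have leading coefficient $mw_m$. Their degrees are $m-1$ and $m-2$. Hence a nonzero element of $W'(z)G[z]$ has degree at least $m-1$, while $W'[z,x]g$ has degree exactly $m-2$ when $g\neq0$. By \eqref{eq:inject}, $\delta$ is injective.

The long exact sequences of \eqref{eq:ses} thus break into \eqref{eq:pos} and \eqref{eq:neg}. The shifts are the degrees of $\theta W'[z,x]$ and of $\theta$. So the two-term complex of a curl of sign $\pm1$ is quasi-isomorphic to $(aq^2)^{\mp1}G$ in homological degree zero. The writhe factor in $\sC_m(D)$ cancels this shift.
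\end{proof}

\subsection{Reidemeister IIb}

\begin{thm}\label{thm:RIIb}
Let $D'$ be obtained from $D$ by a Reidemeister IIb move that removes two crossings. If $D$ has $n$ edges and $m\geq2n$, then $\sC_m(D)\simeq\sC_m(D')$.
\end{thm}

\begin{proof}
One of the two crossings is positive and the other is negative. The bigon between them is an oriented cycle, and we choose local indices so that its edges join the end $y_2$ of each crossing to the end $x_2$ of the other. In tensor products below, which are over $\QQ$, the first factor sits at the positive crossing and the second at the negative one. We write $\sH(X)$ for the homology of the whole diagram with the module $X$ in place of these two factors.

The map $\chi_i$ identifies $q^2S$ with the submodule $vB\subset B$. Apart from the writhe factor, which is the same for $D$ and $D'$, the complex of the two crossings is $q^{-2}$ times
\begin{equation}\label{eq:three}
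t^{-1}\sH(vB\otimes B)\xrightarrow{\ f\ }\sH(vB\otimes S)\oplus\sH(B\otimes B)\xrightarrow{\ f'\ }t\,\sH(B\otimes S).
\end{equation}
Here $f$ is induced by $b\mapsto(\bar b,b)$ and $f'$ by $(s,b)\mapsto s-\bar b$, where the bar denotes $1\otimes\chi_o$.

If either crossing is smoothed, the other becomes a curl whose loop carries a mark. Remove that mark by contraction and apply Proposition \ref{prop:RI}. By \eqref{eq:neg}, the map $\sH(vB\otimes B)\to\sH(vB\otimes S)$ is injective. By \eqref{eq:pos}, the map $\sH(vB\otimes S)\to\sH(B\otimes S)$ is surjective. Hence $f$ is injective and $f'$ is surjective.

Consider the submodule
\[
Z=vB\otimes B+B\otimes uB\ \subset\ B\otimes B .
\]
It is the preimage of $vB\otimes S$ under $1\otimes\chi_o$. We have exact sequences of modules
\begin{align}
&0\to Z\to(vB\otimes S)\oplus(B\otimes B)\to B\otimes S\to0,\label{eq:Z1}\\
&0\to vB\otimes B\to Z\to(B/vB)\otimes uB\to0,\label{eq:Z2}
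\end{align}
where the maps in \eqref{eq:Z1} are given by the same formulas as $f$ and $f'$.

Since $f'$ is surjective, the long exact sequence of \eqref{eq:Z1} identifies $\sH(Z)$ with $\ker f'$. Therefore the inclusion of the subcomplex
\begin{equation}\label{eq:two}
t^{-1}\sH(vB\otimes B)\xrightarrow{\ f\ }\sH(Z)
\end{equation}
into \eqref{eq:three} is a quasi-isomorphism. Since $f$ is injective, the long exact sequence of \eqref{eq:Z2} shows that \eqref{eq:two} maps quasi-isomorphically onto
\[
\sH\bigl((B/vB)\otimes uB\bigr)=q^2\,\sH(V\otimes V).
\]
The factors $q^{-2}$ and $q^2$ cancel. Making both crossings virtual gives $D'$, up to a virtual move and extra marks. All the maps used are natural in the modules at the other crossings, so the theorem follows.
\end{proof}

For $m=0$, Lemma \ref{lem:saddle} gives $\delta=0$. Then \eqref{eq:pos} fails, and this is the only step of the proof that does. It accounts for the failure of the move found in \cite{Abe17}.

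\subsection{Invariance}

\begin{thm}\label{thm:main}
Let $D$ and $D'$ be diagrams of the same oriented virtual link. If $m$ is admissible for both, then $\sC_m(D)\simeq\sC_m(D')$. In particular, $\HW(D)\cong\HW(D')$ as triply graded vector spaces. The same holds if $D$ and $D'$ are related by a sequence of moves that also includes Z-moves.
\end{thm}

\begin{proof}
Every oriented Reidemeister III move is a composite of oriented Reidemeister II moves and the move $\sigma_1\sigma_2\sigma_1\leftrightarrow\sigma_2\sigma_1\sigma_2$; see \cite{Pol10}. So $D$ and $D'$ are joined by a finite sequence of the moves treated in Propositions \ref{prop:braidlike} and \ref{prop:RI} and Theorem \ref{thm:RIIb}. Choose $k\geq m$ at least twice the number of edges of every diagram in the sequence. Then $\sC_k(D)\simeq\sC_k(D')$. Apply $-\Lotimes_{A_k}A_m$ and use \eqref{eq:basechange}.
\end{proof}

Together with Theorem \ref{thm:braid}, this proves Theorem \ref{thm:A}.

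\begin{cor}\label{cor:bundles}
$\HW$ is an invariant of oriented links in any oriented $3$-manifold that is an interval bundle over a surface, and of oriented links in $\mathbb{RP}^3$.
\end{cor}

\begin{proof}
Such a link has a diagram on the base surface, which need not be orientable. The orientation of the total space gives each crossing a sign, and this is all that the definition of $\sC_m(D)$ needs. Two diagrams of the link differ by Reidemeister moves in discs, to which the proofs above apply. The complement of a ball in $\mathbb{RP}^3$ is an interval bundle over $\mathbb{RP}^2$.
\end{proof}

We can now answer the question of Khovanov and Rozansky about a potential of fixed degree.

\begin{thm}\label{thm:fixed}
If $D$ and $D'$ are closures of classical braids on at most $m$ strands and represent the same link, then $\sC_m(D)\simeq\sC_m(D')$. On the other hand, let $m\geq2$, let $U$ be the closure of the trivial braid on $m$ strands, and let $U'$ be its positive stabilization. Then the homologies of $\sC_m(U)$ and $\sC_m(U')$ are not isomorphic, even up to a grading shift.
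\end{thm}

\begin{proof}
The first statement follows from Theorems \ref{thm:braid} and \ref{thm:main}.

For the second, Lemma \ref{lem:resolution} shows that $\sC_m(U)$ consists of a single module. Up to a shift it is $G=A_m[x_1,\dots,x_m]/J$, where $J=(W'(x_1),\dots,W'(x_m))$ has height at least $m$. The complex $\sC_m(U')$ is $\sH(S)\to\sH(B)$ up to shifts. By the long exact sequence, its kernel is the image of $\delta$ and its cokernel is isomorphic to the kernel of $\delta$. We show that both are nonzero.

The prime $(w_1,\dots,w_m)$ contains $J$ and has height $m$. It is therefore minimal over $J$, so it annihilates some nonzero $g\in G$. Lemma \ref{lem:saddle} gives $\delta(g)=0$. Next, evaluate at $W(z)=z^2$ and $z=x_1=\dots=x_m=0$. At this point $J$ and $W'(z)$ vanish, while $W'[z,x_m]=2$. By \eqref{eq:inject}, $\delta(1)\neq0$. So $\sC_m(U')$ has homology in two homological degrees, and $\sC_m(U)$ in only one.
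\end{proof}

\section{Decategorification and specializations of \texorpdfstring{$\HW(L)$}{the homology}}\label{sec:decat}

\subsection{A HOMFLY-PT polynomial for virtual links}

\begin{thm}\label{thm:decat}
If the virtual link $L$ has $\ell$ components, then $(1-q^2)^\ell\,\PP^W(L)$ is a Laurent polynomial in $q,a,t$. The specialization $P^W=\PP^W|_{t=-1}$ satisfies
\[
(aq)^{-1}P^W(L_+)-aq\,P^W(L_-)=(q-q^{-1})P^W(L_0),\qquad P^W(O)=\frac{(aq)^{-1}-aq}{q-q^{-1}},
\]
for every skein triple $L_+,L_-,L_0$ of virtual links.
\end{thm}

\begin{proof}
Each $\sH_m(\Gamma)$ is finitely generated over $A_m[\xx,\yy]$. Hence $\HW(D)$ and the groups $\Tor^{A_m}_*(\sH_m(\Gamma),\QQ)$ are finitely generated over $\QQ[\xx,\yy]$. The two variables of an edge act equally on $\sC_m(D)$. At a crossing, both $\chi_i\chi_o$ and $\chi_o\chi_i$ are multiplication by $v=y_2-x_1=x_2-y_1$, so $v$ is null-homotopic on $F_\pm$. Thus all the variables along one component act equally on $\HW(D)$. It is therefore a finitely generated graded module over a polynomial ring in $\ell$ variables, which proves the first claim.

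Let $\langle D\rangle=(aq^2)^{-\wri(D)}P^W(D)$. This is the sum, with the signs and shifts of the cube, of the Euler characteristics of the groups $\Tor^{A_m}_*(\sH_m(\Gamma),\QQ)$. If $D_\bullet$ has a MOY vertex at the distinguished crossing, then
\[
\langle D_+\rangle=\langle D_0\rangle-q^{-2}\langle D_\bullet\rangle,\qquad\langle D_-\rangle=\langle D_0\rangle-\langle D_\bullet\rangle .
\]
Eliminating $\langle D_\bullet\rangle$ gives the skein relation. The value on $O$ comes from Example \ref{exa:unknot}.
\end{proof}

\begin{example}\label{exa:trefoil}
The virtual trefoil $K$ is the closure of $\sigma^2\tau$ on two strands, where $\tau$ is the virtual crossing. The Rouquier complex of $\sigma^2$ is homotopy equivalent to
\[
S\xrightarrow{\ v\ }tq^{-2}B\xrightarrow{\ u\ }t^2q^{-4}B;
\]
see \cite{Kh07}. The closing edges join $y_1$ to $x_2$ and $y_2$ to $x_1$. Take $m$ large. The module $S$ closes up to one circle, whose homology is $aq^2A_m[x]/(W'(x))$. Since $B$ is symmetric in $y_1$ and $y_2$, its homology is given by \eqref{eq:pos}, and equals
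\[
a^2q^6A_m[x_1,x_2]\big/\bigl(W'(x_1),W'[x_1,x_2]\bigr).
\]
The two relations eliminate $w_1$ and $w_2$, so this is a shifted polynomial ring. The first differential vanishes by the parity of the $a$-degree. The second is multiplication by $x_1-x_2$, which is injective. Hence
\[
\sC_m(K)\simeq a^3q^6A_m[x]/(W'(x))\ \oplus\ t^2a^4q^6A_m[x]/(W'(x),W''(x)).
\]
Using the Koszul resolutions of these two modules, we find
\[
\PP^W(K)=\bigl(a^2q^4+at+a^3q^4t^2\bigr)\,\PP^W(O).
\]
Both parities of the $a$-degree occur. By Theorem \ref{thm:braid}, this never happens for a classical link.
\end{example}

\subsection{\texorpdfstring{$\mathfrak{sl}_N$}{sl(N)} homology and the Jones polynomial}

Let $N\geq1$, and let $m\geq N+1$ be admissible. Let $\QQ_N$ be the quotient of $A_m$ in which $w_{N+1}=1$ and all other $w_k$ vanish. Define $\HH_N(D)$ as the homology of $\sC_m(D)\Lotimes_{A_m}\QQ_N$. It keeps the homological grading and the parity of the $a$-degree, and it has a quantum grading obtained by setting $a=q^{-N-1}$. By \eqref{eq:basechange} and Theorem \ref{thm:main}, it is an invariant of virtual links.

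\begin{lem}\label{lem:parity}
Suppose that the homology of $\sK_m(\Gamma)\otimes_{A_m}\QQ_N$ lies in a single parity. Then it is naturally isomorphic to $\sH_m(\Gamma)\otimes_{A_m}\QQ_N$, and $\Tor^{A_m}_i(\sH_m(\Gamma),\QQ_N)=0$ for $i>0$.
\end{lem}

\begin{proof}
Let $f_{N+1}=w_{N+1}-1$, and let $f_k=w_k$ for the other $k$. Put $K_i=\sK_m(\Gamma)/(f_1,\dots,f_i)$. These are $\ZZ/2$-graded complexes of finitely generated $A_m[\xx,\yy]$-modules. The modules in the conclusion are annihilated by all $f_k$, so we may localize at a maximal ideal containing all $f_k$.

Suppose that $H(K_i)$ vanishes in one parity, and consider the long exact sequence of
\[
0\to K_{i-1}\xrightarrow{\ f_i\ }K_{i-1}\to K_i\to0 .
\]
On $H(K_{i-1})$, the map $f_i$ is surjective in that parity and injective in the other. By Nakayama's lemma, $H(K_{i-1})$ vanishes in that parity too. Hence $f_i$ is injective on $H(K_{i-1})$, with cokernel $H(K_i)$. Descending induction from $i=m$ gives both claims.
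\end{proof}

\begin{thm}\label{thm:slN}
Let $L$ be a virtual link.
\begin{enumerate}
\item There is a spectral sequence from $\HW(L)$ to $\HH_N(L)$. The Euler characteristic of $\HH_N(L)$ is $P^W(L)|_{a=q^{-N-1}}$.
\item If $L$ is classical, then $\HH_N(L)$ is its Khovanov--Rozansky $\mathfrak{sl}_N$ homology.
\item $P^W(L)|_{a=q^{-3}}$ is the Jones polynomial of the virtual link $L$, normalized to be $q+q^{-1}$ on the unknot.
\end{enumerate}
\end{thm}

\begin{proof}
(1) The group $\HH_N(D)$ is the homology of \eqref{eq:explicit} with the differential $\partial-\xi^*_{N+1}$. The added term has degree $ta^2q^{2N+2}$. It raises the $a$-degree and preserves the collapsed quantum grading. The $a$-degrees in \eqref{eq:explicit} are bounded above, so filtering by them gives a convergent spectral sequence with first page $\HW(D)$. By Theorem \ref{thm:decat}, this page is finite dimensional in each collapsed quantum degree. So the Euler characteristics agree.

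(2) Take a classical diagram. By Remark \ref{rem:KR}, the homology of $\sK_m(\Gamma)\otimes\QQ_N$ is the $\mathfrak{sl}_N$ homology of the planar graph $\Gamma$. Khovanov and Rozansky \cite{KR08a} proved that it lies in a single parity. By Lemma \ref{lem:parity}, $\sC_m(D)\Lotimes_{A_m}\QQ_N$ is quasi-isomorphic to their $\mathfrak{sl}_N$ complex.

(3) Let $N=2$, so that $W(z)=z^3$. At a MOY vertex put $s=x_1+x_2$, $p=x_1x_2$, $\tilde s=y_1+y_2$ and $\tilde p=y_1y_2$. As in Remark \ref{rem:KR}, replace $B$ by the factorization with rows
\[
\bigl(\tilde s-s,\ \tilde s^2+s\tilde s+s^2-3\tilde p\bigr),\qquad\bigl(\tilde p-p,\ -3s\bigr).
\]
Contract the first row along its first entry and the second row along its second entry. This replaces $B$ by $aq^4\,\QQ[x_1,x_2,y_1,y_2]/(x_1+x_2,\,y_1+y_2)$, which is the unoriented smoothing with a sign change on each of its arcs.

The complex is now a tensor product over the circles of the smoothed state. Each circle has an even number of sign changes, because they occur exactly where the orientation reverses. Contracting all edges of a circle but one therefore leaves the row $(0,3z^2)$ over $\QQ[z]$, whose homology is $aq^2\QQ[z]/(z^2)$. So Lemma \ref{lem:parity} applies to every resolution. At $a=q^{-3}$, each circle contributes $q+q^{-1}$ and each MOY vertex contributes $q$. Including the writhe factor, a crossing of sign $\pm1$ has weight $q^{\mp1}$ for its oriented smoothing and $-q^{\mp2}$ for its unoriented smoothing. This is Kauffman's state sum \cite{Ka99}, and (1) completes the proof.
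\end{proof}

For example, the virtual trefoil of Example \ref{exa:trefoil} gives $(q^{-2}-q^{-3}+q^{-5})(q+q^{-1})$.

\begin{rem}
For nonclassical links and $N\geq3$, we do not know whether $\HH_N(L)$ always agrees with the extension of $\mathfrak{sl}_N$ homology in \cite{KR07}. It does whenever Lemma \ref{lem:parity} applies to all resolutions of some diagram. We also do not know whether the formulas for mirror images and disjoint unions hold for $\HW$ on nonclassical links.
\end{rem}

\subsection{The virtual braid index}

Let $\alpha(L)$ be the largest $a$-degree in which $\HW(L)$ is nonzero. It exists by Theorems \ref{thm:decat} and \ref{thm:slN}(3), since the Jones polynomial of a virtual link is nonzero. Let $\bar L$ be the link obtained by switching all crossings. The following extends the inequality of Morton \cite{Mor86} and of Franks and Williams \cite{FW87}.

\begin{thm}\label{thm:MFW}
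If $L$ is the closure of a virtual braid $\beta$ on $n$ strands, then $\alpha(L)\leq\wri(\beta)+n$. Consequently,
\[
n\geq\tfrac12\bigl(\alpha(L)+\alpha(\bar L)\bigr).
\]
\end{thm}

\begin{proof}
By Lemma \ref{lem:marks}, we can compute $\sC_m$ with only $n$ exterior generators $\theta_i$. Each has $a$-degree one, while the $w_k$ and $\xi_k$ have negative $a$-degree. So \eqref{eq:explicit} lies in $a$-degrees at most $\wri(\beta)+n$. Add to this the same inequality for the mirror braid, whose writhe is $-\wri(\beta)$.
\end{proof}

\appendix

\section{Virtual saddle maps for a curl}\label{sec:appendix}

We keep the notation of Section \ref{sub:RI}.

\begin{proof}[Proof of Lemma \ref{lem:saddle}]
Let $M'$ be the tensor product of the modules at the marks and at the other crossings. Let $\Lambda'$ be the exterior algebra on the edges other than the loop, and put
\[
Y=\Lambda'\otimes A_m\otimes M'\otimes\QQ[x_1,y_1].
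\]
Let $d'$ be the sum of the terms of $d$ belonging to these edges. The symmetric functions of the incoming and of the outgoing variables of $M'$ act equally on $M'$. Therefore
\[
(d')^2=W(x_1)-W(y_1)=u\,W[x_1,y_1].
\]
The element $u=x_1-y_1$ acts injectively on $Y$, and $\bar Y=Y/uY$. For $X=S,B,V$ we have
\[
\sK(X)=\Lambda(\theta)\otimes Y\otimes_{\QQ[x_1,y_1]}X,\qquad d=d'-u\,\theta^*+W[x_2,y_2]\,\theta ,
\]
since $x_2-y_2=-u$ on $X$. As $V=\QQ[x_1,y_1]$, we have $\sK(V)=\Lambda(\theta)\otimes Y$. The contraction $\sK(V)\to\bar Y$ sends $c+\theta c'$ to the class of $c$.

Represent $g\in G$ by a cycle in $\bar Y$, and lift this cycle to $c\in Y$. Then $d'c=uc'$ for some $c'\in Y$. Applying $d'$ again and cancelling $u$ gives $d'c'=W[x_1,y_1]\,c$. In $\sK(B)$ we compute
\begin{align}
d(\theta c)&=-u\,(c+\theta c'),\label{eq:mu}\\
d(c+\theta c')&=\theta\,\bigl(W[x_2,y_2]-W[x_1,y_1]\bigr)\,c.\label{eq:delta}
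\end{align}
Adding and subtracting $W[y_1,y_2]$, and using $x_2-y_1=y_2-x_1=v$, we obtain
\[
W[x_2,y_2]-W[x_1,y_1]=v\,\bigl(W[x_2,y_1,y_2]+W[x_1,y_1,y_2]\bigr)
\]
on $B$. So \eqref{eq:delta} shows that $c+\theta c'$ becomes a cycle in $\sK(V)$, and this cycle represents $g$.

To compute $\mu(\theta g)$, we lift the cycle $\theta c$ from $\sK(S)$ to $\sK(B)$, apply $d$, and divide by $u$. By \eqref{eq:mu}, the result is $-g$. To compute $\delta(g)$, we lift $c+\theta c'$ from $\sK(V)$ to $\sK(B)$, apply $d$, and divide by $v$. In $S$ we have $x_1=y_1=x$ and $x_2=y_2=z$, so \eqref{eq:delta} gives
\[
\delta(g)=\theta\,\bigl(W[z,z,x]+W[z,x,x]\bigr)\,g .
\]
Finally, $(z-x)\bigl(W[z,z,x]+W[z,x,x]\bigr)=W[z,z]-W[x,x]=W'(z)-W'(x)$. The sum in parentheses is therefore $W'[z,x]$.
\end{proof}

\end{document}
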